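# Global exact controllability of the Schrödinger equation by deformations of the domain, in arbitrary time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We control the free Schrödinger equation with Dirichlet conditions by moving the boundary of a domain in $\mathbb R^d$, $d\ge2$. Duca, Joly and Turaev proved approximate controllability in $L^2$, in a time that depends on the states and on the accuracy. We prove that in every smooth bounded domain, any sufficiently regular state can be steered *exactly* to any other such state of the same norm, in *any prescribed time*. Alternatively, this can be done in large time by an arbitrarily small deformation. We also prove approximate controllability in any prescribed time for all the domains considered by Duca, Joly and Turaev.

## 1. Introduction

We study
$$
i\partial_tu=-\Delta u\ \text{ in }\Omega(t),\qquad u=0\ \text{ on }\partial\Omega(t), \tag{1}
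$$
where the domain is the control.

A *$C^k$ motion* is a map $h\in C^k([0,T]\times\mathbb R^d;\mathbb R^d)$ such that each $h(t,\cdot)$ is a diffeomorphism. We put $\Omega(t)=h(t,\Omega)$. A *loop* is a motion equal to the identity for $t$ near $0$ and $T$. Only the restriction of $h$ to $\overline\Omega$ matters, so the dilations used below may be cut off outside a large ball. We write $\|\cdot\|$ for the $L^2$ norm, and $\langle\cdot,\cdot\rangle$ is antilinear in its first argument.

### Known results

The best global result I know of for $d\ge2$ is the following.

**Theorem A** (Duca–Joly–Turaev [DJT, Theorem 1.1]). *Let $\Omega\subset\mathbb R^d$, $d\geq2$, be a bounded connected open set which is $C^2$ or a $C^2$-curved polyhedron. Let $u_0,u_1\in L^2(\Omega)$ have the same norm, and let $\varepsilon>0$. There are $T>0$ and a smooth motion with $\Omega(0)=\Omega(T)=\Omega$ such that the solution of (1) starting from $u_0$ satisfies $\|u(T)-u_1\|\le\varepsilon$.*

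The earlier exact results for (1) are essentially one-dimensional. Beauchard [B] proved exact controllability between neighbourhoods of eigenstates on an interval; see [BLT] for a nonlinear equation. Moyano [Moy] proved local exact controllability for radial states in a disc. Approximate controllability of a particle in a box with moving walls is studied in [BLP].

More is known when the control is a potential, which is a different problem. Puel [Pu] proved local exact controllability for $d\le3$. Beauchard and Pozzoli [BP] gave examples of small-time global approximate controllability. Nersesyan [N2] recently proved small-time global exact controllability on the circle; see also [BDR].

### New results

Except in Theorem 3, $\Omega\subset\mathbb R^d$, $d\ge2$, is a bounded connected open set with $C^\infty$ boundary and outer normal $\nu$. Let $A=-\Delta$ be the Dirichlet Laplacian. Its eigenvalues are $\lambda_1<\lambda_2\le\cdots$, with real orthonormal eigenfunctions $\phi_j$. Put
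$$
\mathcal D^m=D(A^m)=\{f\in H^{2m}(\Omega):\Delta^jf|_{\partial\Omega}=0\text{ for }0\le j<m\},\qquad \mathcal D^\infty=\bigcap_m\mathcal D^m .
$$
The space $\mathcal D^\infty$ contains $C_c^\infty(\Omega)$ and all finite combinations of eigenfunctions. Throughout, we fix an integer $k\ge4$ and set
$$
m=7(k+4d+24).
$$
I have not tried to optimize this value.

**Theorem 1 (global exact controllability).** *Let $u_0,u_1\in\mathcal D^m$ with $\|u_0\|=\|u_1\|$.*

*(a) For every $T>0$ there is a $C^k$ loop on $[0,T]$ such that the solution of (1) with $u(0)=u_0$ satisfies $u(T)=u_1$.*

*(b) For every $\varepsilon>0$ there are $T>0$ and a $C^k$ loop with the same property and with $\|h-\mathrm{id}\|_{C^k([0,T]\times\mathbb R^d)}\le\varepsilon$.*

*In both cases the loop can be taken $C^\infty$ if $u_0,u_1\in\mathcal D^\infty$.*

The main step is a local theorem, in which only part of the boundary needs to move. Call an open set $\Gamma\subset\partial\Omega$ *observing* if
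$$
\|\nabla f\|^2\le C\big(\|(A-\lambda)f\|^2+\|\partial_\nu f\|^2_{L^2(\Gamma)}\big)\qquad(f\in\mathcal D^1,\ \lambda\in\mathbb R). \tag{2}
$$
We check in Section 3 that $\{x\in\partial\Omega:(x-x_0)\cdot\nu>0\}$ is observing for every $x_0\in\mathbb R^d$. In particular, $\partial\Omega$ is observing.

**Theorem 2 (local exact controllability).** *Let $\Gamma$ be observing and let $\mathcal O\subset\mathbb R^d$ be an open neighbourhood of $\overline\Gamma$. For all $T,\varepsilon,M>0$ there is $\delta_*>0$ with the following property. If $u_0\in\mathcal D^m$ satisfies*
$$
\|u_0\|=1,\qquad\|A^mu_0\|\le M,\qquad\|u_0-\phi_1\|\le\delta_*,
$$
*then a $C^k$ loop on $[0,T]$ steers $u_0$ to $e^{-i\lambda_1T}\phi_1$. The loop is the identity outside $\mathcal O$ and satisfies $\|h-\mathrm{id}\|_{C^k}\le\varepsilon$. It is $C^\infty$ if $u_0\in\mathcal D^\infty$.*

Theorems 1 and 2 are proved without using Theorem A. For nonsmooth domains we do not obtain exact controllability, but we remove the restriction on the time.

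**Theorem 3.** *In Theorem A, the time $T>0$ can be prescribed arbitrarily.*

Theorem 1 is sharp in the following ways, as we check at the end of Section 2.

- Smooth loops preserve $\mathcal D^\infty$. So the set reachable from $u_0\in\mathcal D^\infty$ by smooth loops, in any given time, is *exactly* $\{u_1\in\mathcal D^\infty:\|u_1\|=\|u_0\|\}$.
- $C^4$ loops preserve $\mathcal D^1$, so they cannot give exact controllability on the whole $L^2$ sphere.
- Parts (a) and (b) cannot be combined. With small deformations there is a positive minimal time, even for approximate controllability.

### Method and credits

The control acts on the principal part of the operator, so the linearized problem loses derivatives. We use a Newton iteration with smoothing, in the spirit of Moser [Mos], and perform each step *on a new time interval*. As a result, we only ever invert the linearization at the ground state of the fixed domain. The intervals can be given summable lengths, because the iteration converges much faster than the cost of the linear control grows.

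Iterations on shrinking time intervals are familiar for parabolic equations [LR, ACU]. Real boundary controls for the linear Schrödinger equation appear in [Pu]. Section 3 uses the resolvent method of Burq and Zworski [BZ] and a variant of Haraux's method of adding frequencies [H]. Section 5 uses resonant averaging, as in [C], and combines approximate and local exact control as in [N1]. The change of variables in Section 6 is classical [B, Moy], and dilations are used to contract time in [BP].

## 2. The equation on a fixed domain

For a real vector field $Y$ put $S_Y=Y\cdot\nabla+\frac12\operatorname{div}Y$. This operator is skew-symmetric on $H_0^1(\Omega)$.

Let $h$ be a $C^4$ motion. As in [DJ], use the unitary map $h^\sharp u=|\det D_yh|^{1/2}\,u\circ h$. By the chain rule, $v=h^\sharp u$ solves
$$
i\partial_tv=H(t)v,\qquad H(t)=h^\sharp(-\Delta)(h^\sharp)^{-1}+iS_W,\qquad W=(D_yh)^{-1}\partial_th. \tag{3}
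$$
Each $H(t)$ is self-adjoint with domain $\mathcal D^1$, and $H\in C^1([0,T];\mathcal L(\mathcal D^1,L^2))$.

For any family $H$ with these two properties we have Kato's theorem [Pa, Chapter 5, Theorems 4.8 and 5.3]: if $K\in C^1([0,T];\mathcal L(L^2))$, $f\in C^1([0,T];L^2)$ and $v(0)\in\mathcal D^1$, then $iv'=(H+K)v+f$ has a unique solution in $C(\mathcal D^1)\cap C^1(L^2)$. For $K=0$ and $f=0$, the solutions define a unitary propagator $U(t,s)$ on $L^2$.

### Higher regularity

**Lemma 4.** *Assume in addition that $H$ is $C^\infty$ in time and is constant near $0$ and near $T$. Let $\mu\ge1$, $iv'=Hv$ and $v(0)\in D(H(0)^\mu)$. Then $v\in C^\mu(L^2)\cap C^{\mu-1}(\mathcal D^1)$ and $v(T)\in D(H(T)^\mu)$. For $j\le\mu$, the derivatives $v_j=\partial_t^jv$ satisfy*
$$
v_j(t)=U(t,0)v_j(0)-i\int_0^tU(t,s)f_j(s)\,ds,\qquad f_j=\sum_{a=1}^j\binom jaH^{(a)}v_{j-a}. \tag{4}
$$

*Proof.* The regularity for $\mu=1$ is Kato's theorem. Suppose it holds for some $\mu$. By duality, $H(t)$ extends to a smooth family of operators $L^2\to(\mathcal D^1)^*$. Differentiating the equation gives $iv_j'=Hv_j+f_j$, in $L^2$ for $j<\mu$ and in $(\mathcal D^1)^*$ for $j=\mu$. Pairing with $U(t,0)\varphi$, $\varphi\in\mathcal D^1$, gives (4).

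Now let $v(0)\in D(H(0)^{\mu+1})$. The functions $f_{\mu-1}$ and $f_\mu-\mu H'v_{\mu-1}$ belong to $C^1(L^2)$, and
$$
v_{\mu-1}=(H+i)^{-1}(iv_\mu+iv_{\mu-1}-f_{\mu-1}).
$$
Hence $f_\mu=Kv_\mu+f$, where $K=i\mu H'(H+i)^{-1}$ and $f\in C^1(L^2)$. Also $v_\mu(0)=(-iH(0))^\mu v(0)\in\mathcal D^1$. Kato's theorem gives a solution of $iz'=(H+K)z+f$ in $C(\mathcal D^1)\cap C^1(L^2)$ with this initial value. It equals $v_\mu$ by (4) and Gronwall's lemma. This completes the induction.

Finally, near $T$ the function $v$ is a $C^\mu$ orbit of $e^{-itH(T)}$, so $v(T)\in D(H(T)^\mu)$. ∎

**Lemma 5.** *In Lemma 4, let $H=A+B(t)$ with $B=0$ near $0$ and $T$. Suppose that*
$$
\|B^{(a)}(t)f\|\le c_a\,\eta\Lambda^a\|Af\|\qquad(0\le a\le\mu), \tag{5}
$$
*where $\Lambda\ge1$, $\eta\le1$ and $c_0\eta\le\frac12$. Then*
$$
\|A^\mu v(T)\|+\Lambda^{\mu-1}\sup_t\|Av(t)\|\le Ce^{C\eta\Lambda T}\big(\|A^\mu v(0)\|+\Lambda^\mu\|v(0)\|\big),
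$$
*where $C$ depends only on $\mu,c_0,\dots,c_\mu$.*

*Proof.* Put $E=\sum_{j\le\mu}\Lambda^{\mu-j}\|v_j\|$. For $j<\mu$, the identity $iv_{j+1}=Av_j+Bv_j+f_j$ gives
$$
\|Av_j\|\le2\|v_{j+1}\|+C\sum_{a=1}^j\Lambda^a\|Av_{j-a}\|.
$$
By induction, $\Lambda^{\mu-1-j}\|Av_j\|\le CE$ for $j<\mu$. Therefore $\Lambda^{\mu-j}\|f_j\|\le C\eta\Lambda E$ for $j\le\mu$. By (4) and Gronwall's lemma, $E(t)\le e^{C\eta\Lambda t}E(0)$.

At $t=0$ and $t=T$ we have $v_j=(-iA)^jv$. We conclude using $\Lambda^{\mu-j}\|A^jf\|\le\|A^\mu f\|+\Lambda^\mu\|f\|$. ∎

### Linearization

Let $h=\mathrm{id}+X$ with $X$ small in $C^3$. By (3), $B=H-A$ is a differential operator of order at most two. Its coefficients are smooth functions of the derivatives of $X$ of order at most three, and they vanish when $X=0$. The part of $B$ that is linear in $X$ is
$$
B_1=[\Delta,S_X]+iS_{\partial_tX},\qquad\text{and}\qquad\|(B-B_1)f\|\le C\|X\|_{C^3}^2\|Af\|. \tag{6}
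$$

Put $b_j=\partial_\nu\phi_j$. By Hopf's lemma, $b_1$ vanishes nowhere on $\partial\Omega$. Since $S_Y\phi_j=(Y\cdot\nu)b_j$ on $\partial\Omega$, Green's formula gives
$$
\langle\phi_l,[\Delta,S_Y]\phi_j\rangle=(\lambda_j-\lambda_l)\langle\phi_l,S_Y\phi_j\rangle-\int_{\partial\Omega}(Y\cdot\nu)\,b_jb_l. \tag{7}
$$

### Three elementary facts

These facts also hold for the domains of Theorem A.

*Time reversal.* If $u$ solves (1) on $\Omega(t)$, then $\overline{u(T-t)}$ solves (1) on $\Omega(T-t)$.

*Recurrence.* There are times $t_n\to+\infty$ such that $e^{-it_nA}\to I$ strongly, on $L^2$ and on each $D(A^\mu)$. This follows from Dirichlet's simultaneous approximation theorem, applied to finitely many eigenvalues at a time.

*Speed limit.* Suppose that the support of $f\in C_c^\infty(\mathbb R^d)$ stays inside the moving domain between times $t'$ and $t$. Testing (1) against $f$ gives
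$$
|\langle f,u(t)\rangle-\langle f,u(t')\rangle|\le|t-t'|\,\|\Delta f\|\,\|u(t')\|. \tag{8}
$$

We can now check the sharpness statements of Section 1. The first two follow from Lemma 4 and Kato's theorem. For the third, fix $f\in C_c^\infty(\Omega)$ with $\|f\|=1$. If $\|h-\mathrm{id}\|_{C^0}<\operatorname{dist}(\operatorname{supp}f,\partial\Omega)$, then (8) applies on $[0,T]$. Steering $f$ to within distance $1$ of $-f$ then requires $T\ge1/\|\Delta f\|$.

## 3. A real moment problem in short time

We recall Rellich's identity, which follows by integration by parts. For a smooth real field $Y$, $f\in\mathcal D^1$ and $\lambda\in\mathbb R$,
$$
\int_{\partial\Omega}(Y\cdot\nu)|\partial_\nu f|^2=-2\operatorname{Re}\langle S_Yf,(A-\lambda)f\rangle+\operatorname{Re}\int_\Omega\Big(2\sum_{i,j}\partial_iY_j\,\partial_if\,\overline{\partial_jf}+\bar f\,\nabla\operatorname{div}Y\cdot\nabla f\Big).
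$$
By Poincaré's inequality, $\|S_Yf\|\le C\|\nabla f\|$. For $Y=x-x_0$ the last integral is $2\|\nabla f\|^2$, and we obtain (2) for $\Gamma=\{(x-x_0)\cdot\nu>0\}$. For a field with $Y=\nu$ on $\partial\Omega$ we obtain
$$
\|\partial_\nu f\|^2_{L^2(\partial\Omega)}\le C\big(\|(A-\lambda)f\|^2+\|\nabla f\|^2\big). \tag{9}
$$

Put $\omega_j=\lambda_j-\lambda_1$.

**Proposition 6.** *Let $\Gamma$ be observing and let $I$ be an interval of length $T\le1$. For every $\zeta\in\ell^2(\mathbb N;\mathbb C)$ with $\zeta_1\in\mathbb R$, there is a real function $g\in L^2(I\times\Gamma)$ such that*
$$
\int_I\int_\Gamma g\,b_j\,e^{i\omega_jt}=\zeta_j\quad(j\ge1),\qquad\|g\|_{L^2}\le\exp(CT^{-d-1})\|\zeta\|_{\ell^2}.
$$
*The constant $C$ depends only on $\Omega$ and $\Gamma$.*

*Proof.* Use the index set $\mathbb J=\{1\}\cup\{\pm j:j\ge2\}$, with $\omega_{-j}=-\omega_j$, $\lambda_{-j}=\lambda_j$ and $b_{-j}=b_j$. For finitely supported $c=(c_j)_{j\in\mathbb J}$ put
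$$
F_c(t)=\sum c_je^{i\omega_jt}b_j,\qquad|c|_0^2=\sum|c_j|^2,\qquad|c|_1^2=\sum\lambda_j|c_j|^2 .
$$
Write $\|F\|_{(S)}$ for the norm in $L^2((0,S)\times\Gamma)$. We shall prove that
$$
|c|_0\le\exp(CT^{-d-1})\,\|F_c\|_{(T)}. \tag{10}
$$

*Step 1: stationary estimates.* For $\omega\in\mathbb R$ put $R=\sum|\omega_j-\omega|^2|c_j|^2$. We claim that
$$
|c|_1^2\le C\big(R+\|F_c(0)\|^2_{L^2(\Gamma)}\big),\qquad\|F_c(0)\|_{L^2(\Gamma)}^2\le C\big(R+|c|_1^2\big). \tag{11}
$$
By symmetry we may assume $\omega\ge0$. Let $f^+=\sum_{j\ge1}c_j\phi_j$ and $f^-=\sum_{j\ge2}c_{-j}\phi_j$. For $j\ge2$ we have $|\omega_{-j}-\omega|\ge(1-\lambda_1/\lambda_2)\lambda_j$. Hence
$$
\|\nabla f^-\|^2+\|\partial_\nu f^-\|^2_{L^2(\Gamma)}\le C\|Af^-\|^2\le CR .
$$
Applying (2) and (9) to $f^+$ with $\lambda=\lambda_1+\omega$ proves (11).

*Step 2: integration in frequency.* Let $\beta\in H^1(\mathbb R)$ have compact support, and write $\hat\beta(\xi)=\int\beta(t) e^{i\xi t}dt$. Apply (11) to the sequence $c_j\hat\beta(\omega_j-\omega)$, integrate in $\omega$, and use Plancherel's theorem. With $\beta(t)=\sin(\pi t/S)\mathbf 1_{[0,S]}(t)$, the first inequality gives
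$$
|c|_1^2\le C_0\big(S^{-2}|c|_0^2+S^{-1}\|F_c\|_{(S)}^2\big)\qquad(S>0). \tag{12}
$$
We may assume $C_0\ge\lambda_1$. Fix $T_0\ge1$ with $C_0T_0^{-2}\le\lambda_1/2$. Use (12) with $S=T_0$, and use the second inequality of (11) with a fixed $\beta$ equal to $1$ on $[0,T_0]$. This gives
$$
C^{-1}|c|_1\le\|F_c\|_{(T_0)}\le C|c|_1. \tag{13}
$$

*Step 3: adding the low frequencies.* Let $\mathbb J_0=\{j\in\mathbb J:\lambda_j\ge8C_0T^{-2}\}$. By Weyl's bound, its complement has $N$ elements with $1\le N\le CT^{-d}$. Add them one at a time to obtain $\mathbb J_0\subset\dots\subset\mathbb J_N=\mathbb J$. Put $\sigma=T/(2N)$ and $Q=\lceil T_0/\sigma\rceil$. We claim that for $c$ supported in $\mathbb J_n$,
$$
\|F_c\|_{(T_0)}\le K_n\|F_c\|_{(T/2+n\sigma)},\qquad K_n=C_1T^{-1/2}(3Q)^n, \tag{14}
$$
with a constant $C_1\ge1$. For $n=0$ this follows from (12) with $S=T/2$ and from (13).

Let $c$ be supported in $\mathbb J_{n+1}=\mathbb J_n\cup\{l\}$. The function
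$$
G(t)=F_c(t+\sigma)-e^{i\omega_l\sigma}F_c(t)
$$
equals $F_{c'}$ for some $c'$ supported in $\mathbb J_n$. Iterate the identity $F_c(t)=e^{i\omega_l\sigma}F_c(t-\sigma)+G(t-\sigma)$ until the argument of $F_c$ lies in $[0,\sigma)$. This gives
$$
\|F_c\|_{(T_0)}\le Q\|F_c\|_{(\sigma)}+Q\|G\|_{(T_0)}\le Q(1+2K_n)\|F_c\|_{(T/2+(n+1)\sigma)},
$$
which proves (14). No gap between the frequencies was used.

Since $Q\le CT^{-d-1}$, we have $K_N\le\exp(CT^{-d-1})$. Together with (13), this proves (10).

*Step 4: duality.* Estimate (10) is invariant under translation of the time interval. Put $\zeta_{-j}=\overline{\zeta_j}$. By (10), the map $F_c\mapsto\sum_{j\in\mathbb J} c_j\zeta_j$ is a well-defined bounded functional on a subspace of $L^2(I\times\Gamma)$. Riesz's theorem gives a complex $g$, with the required bound, that solves the moment equations for all $j\in\mathbb J$. The function $\bar g$ solves them too, so we take $\operatorname{Re}g$. ∎

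## 4. Proof of Theorem 2

Fix $\Gamma$ and $\mathcal O$, and put
$$
r=2d+12,\qquad\tau(\Lambda)=(\log\Lambda)^{-1/(d+2)}.
$$

**Lemma 7 (one Newton step).** *There is $\Lambda_*$ with the following property. Let $\Lambda\ge\Lambda_*$ and $\tau=\tau(\Lambda)$. Let $u\in\mathcal D^1$ satisfy $\|u\|=1$ and $\delta:=\|u-\phi_1\|\le\Lambda^{-r}$. Then there is a loop $\mathrm{id}+X$, with $X\in C_c^\infty((0,\tau)\times\mathcal O;\mathbb R^d)$, such that*
$$
\|X\|_{C^j}\le C_j\Lambda^{j+d+2}\delta\qquad(j\ge0). \tag{15}
$$
*For every $\mu\geq1$ with $u\in\mathcal D^\mu$, the state $u^+=e^{i\lambda_1\tau}U(\tau,0)u$ belongs to $\mathcal D^\mu$ and satisfies*
$$
\|A^\mu u^+\|\le C_\mu\big(\|A^\mu u\|+\Lambda^\mu\big), \tag{16}
$$
$$
\|u^+-\phi_1\|\le\Lambda^r\delta^2+C_\mu\Lambda^{-\mu}\|A^\mu u\|. \tag{17}
$$
*The constants do not depend on $u$ or $\Lambda$, and neither $\Lambda_*$ nor $X$ depends on $\mu$.*

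*Proof.* *Step 1: the control.* Let $P_\Lambda$ be the spectral projector of $A$ on $[0,\Lambda]$. Since $\|u\|=1$, we have $\operatorname{Re}\langle\phi_1,u-\phi_1\rangle=-\delta^2/2$. Put
$$
z^0=P_\Lambda(u-\phi_1)+\tfrac12\delta^2\phi_1 .
$$
Then $\langle\phi_1,z^0\rangle\in i\mathbb R$, and
$$
\|z^0\|\le\delta,\qquad\|Az^0\|\le\Lambda\delta,\qquad\|u-\phi_1-z^0\|\le\tfrac12\delta^2+\Lambda^{-\mu}\|A^\mu u\|. \tag{18}
$$

Fix an even nonnegative $\rho\in C_c^\infty(-1,1)$ with integral $1$, and let $\rho_\Lambda(t)=\Lambda\rho(\Lambda t)$. The function $\hat\rho$ is real, and $\hat\rho\ge\cos1>\frac12$ on $[-1,1]$. Apply Proposition 6 on $I=(\tau/3,2\tau/3)$ with
$$
\zeta_j=\frac{i\langle\phi_j,z^0\rangle}{\hat\rho(\omega_j/\Lambda)}\ \text{ if }\lambda_j\le\Lambda,\qquad\zeta_j=0\ \text{ otherwise}.
$$
Since $\tau^{-d-1}=o(\log\Lambda)$, the resulting real function $g$ satisfies $\|g\|_{L^2}\le\Lambda\delta\le1$ for large $\Lambda$. Extend $g$ by zero to $\mathbb R\times\partial\Omega$.

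Let $\Pi$ be the spectral projector on $[0,\Lambda^2]$ of the nonnegative Laplace–Beltrami operator of $\partial\Omega$. Fix a real $\chi\in C^\infty(\partial\Omega)$ that equals $1$ on $\Gamma$ and is supported in $\mathcal O$. Define the real function
$$
\theta=b_1^{-1}\chi\,\Pi(\rho_\Lambda*_tg).
$$
Extend it to the vector field $X(t,y)=\chi_0(y)\,\theta(t,\pi(y))\,\nu(\pi(y))$. Here $\pi$ is the nearest-point projection onto $\partial\Omega$, and $\chi_0$ is a fixed cutoff equal to $1$ on $\partial\Omega$ and supported in a sufficiently thin collar. For large $\Lambda$ we have $\Lambda^{-1}<\tau/3$, so $X$ has compact support in $(0,\tau)\times\mathcal O$.

The Cauchy–Schwarz and Sobolev inequalities give
$$
\sup_t\|\partial_t^a(\rho_\Lambda*g)\|_{L^2(\partial\Omega)}\le C_a\Lambda^{a+1/2}\|g\|_{L^2},\qquad\|\Pi f\|_{C^j}\le C_j\Lambda^{j+d}\|f\|_{L^2(\partial\Omega)} .
$$
These imply (15).

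Put $\eta=\Lambda^{d+5}\delta$, so that $\eta\le\Lambda^{-1}$ and $\|\partial_t^aX\|_{C^3}\le C_a\eta\Lambda^a$. For large $\Lambda$, the map $\mathrm{id}+X$ is therefore a loop. By the chain rule, both $B$ and $B_1$ satisfy (5) for all $a$, with constants independent of $u$ and $\Lambda$. Since $\eta\Lambda\tau\le1$, Lemma 5 gives (16).

*Step 2: the linearized equation.* Let $\psi(t)=e^{-i\lambda_1t}\phi_1$, and let $z$ solve
$$
iz'=Az+B_1\psi,\qquad z(0)=z^0 .
$$
By (6) and (7),
$$
e^{i\omega_jt}\langle\phi_j,B_1\phi_1\rangle=i\frac d{dt}\Big(e^{i\omega_jt}\langle\phi_j,S_X\phi_1\rangle\Big)-e^{i\omega_jt}\int_{\partial\Omega}\theta\,b_1b_j .
$$
Since $X$ vanishes at both ends of the interval, it follows that
$$
\begin{aligned}
e^{i\lambda_j\tau}\langle\phi_j,z(\tau)\rangle&=\langle\phi_j,z^0\rangle+i\hat\rho(\omega_j/\Lambda)\iint g\,\Pi(\chi b_j)\,e^{i\omega_jt}\\
&=-i\hat\rho(\omega_j/\Lambda)\iint g\,(1-\Pi)(\chi b_j)\,e^{i\omega_jt}.
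\end{aligned}
$$
The second equality uses $\chi g=g$ and the choice of $\zeta$.

For each integer $s\ge1$, elliptic regularity and the trace theorem give $\|\chi b_j\|_{H^{2s}(\partial\Omega)}\le C_s\lambda_j^{s+1}$. Also, $\hat\rho$ decreases rapidly and $1+\omega_j/\Lambda\ge\lambda_j/\Lambda$. Hence
$$
\|(1-\Pi)(\chi b_j)\|_{L^2(\partial\Omega)}\le C_s\Lambda^{-2s}\lambda_j^{s+1},\qquad|\hat\rho(\omega_j/\Lambda)|\le C_s(\Lambda/\lambda_j)^{s+1+d}.
$$
Thus $|\langle\phi_j,z(\tau)\rangle|\le C_s\Lambda^{d+1-s}\lambda_j^{-d}$. By Weyl's bound, $\sum\lambda_j^{-2d}<\infty$. Taking $s=\mu+d+1$ gives
$$
\|z(\tau)\|\le C_\mu\Lambda^{-\mu}\le C_\mu'\Lambda^{-\mu}\|A^\mu u\|. \tag{19}
$$

*Step 3: the quadratic error.* Put $f=B_1\psi$. Integration by parts in Duhamel's formula gives
$$
Az(t)=e^{-itA}Az^0-f(t)+\int_0^te^{-i(t-t')A}f'(t')\,dt',
$$
so $\|Az(t)\|\le C\eta\Lambda$. Next,
$$
(i\partial_t-H)(\psi+z)=-(B-B_1)\psi-Bz .
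$$
By (5) and (6), the right side has norm at most $C\eta^2\Lambda=C\Lambda^{2d+11}\delta^2$. Since $U$ is unitary and $\tau\le1$,
$$
\|u^+-\phi_1\|\le\|u-\phi_1-z^0\|+C\Lambda^{2d+11}\delta^2+\|z(\tau)\| .
$$
Together with (18) and (19), this gives (17) for large $\Lambda$. ∎

**Proof of Theorem 2.** Put $p=k+2r$, so that $m=7p$. Let $\Lambda_0$ be large, with $\Lambda_0^{3m/4}\ge M$, and set
$$
\Lambda_{n+1}=\Lambda_n^{3/2},\qquad\delta_*=\Lambda_0^{-p}.
$$
Starting from $u^0=u_0$, define $u^{n+1}=(u^n)^+$ by Lemma 7 with $\Lambda=\Lambda_n$. Call the corresponding field $X_n$. We claim that
$$
\delta_n:=\|u^n-\phi_1\|\le\Lambda_n^{-p},\qquad\|A^mu^n\|\le\Lambda_n^{3m/4}. \tag{20}
$$
This holds for $n=0$. If it holds for $n$, then Lemma 7 applies and gives
$$
\delta_{n+1}\le\Lambda_n^{r-2p}+C_m\Lambda_n^{-7p/4}\le\Lambda_n^{-3p/2},\qquad\|A^mu^{n+1}\|\le2C_m\Lambda_n^m\le\Lambda_n^{9m/8}.
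$$
Here we used that $p>2r$ and that $\Lambda_0$ is large. This proves (20).

The lengths $\tau(\Lambda_n)=(2/3)^{n/(d+2)}\tau(\Lambda_0)$ are summable. Put $t_n=\sum_{j<n}\tau(\Lambda_j)$. For large $\Lambda_0$ we have $t_\infty<T$. By (15) and (20), we also have
$$
\sum_n\|X_n\|_{C^k}\le C\sum_n\Lambda_n^{-1}\le\varepsilon .
$$
The fields $X_n(t-t_n,\cdot)$ have disjoint supports in time. Hence
$$
h(t,\cdot)=\mathrm{id}+\sum_nX_n(t-t_n,\cdot)
$$
is a $C^k$ loop on $[0,T]$ with the required size and support.

The corresponding solution $v$ of (3) is continuous in $L^2$, and $v(t_n)=e^{-i\lambda_1t_n}u^n$. Therefore $v(t_\infty)=e^{-i\lambda_1t_\infty}\phi_1$. The domain is at rest after $t_\infty$, so $u(T)=e^{-i\lambda_1T}\phi_1$.

Suppose now that $u_0\in\mathcal D^\infty$. We show that the same loop is smooth. Fix $\mu\ge1$ and put $R_n=\Lambda_n^{-3\mu/4}\|A^\mu u^n\|$. By (16), $R_{n+1}\le C_\mu\Lambda_n^{-\mu/8}(R_n+1)$, so $(R_n)$ is bounded. Then (17) gives
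$$
\delta_{n+1}\le\Lambda_n^r\delta_n^2+O(\Lambda_n^{-\mu/4})\qquad\text{for every }\mu .
$$
Consequently $\delta_n=O(\Lambda_n^{-q})$ implies $\delta_n=O(\Lambda_n^{-q'})$, where $q'-2r=\frac43(q-2r)$. Starting from $q=p>2r$, we obtain $\delta_n=O(\Lambda_n^{-q})$ for every $q$. By (15), the series defining $h$ converges in every $C^j$. ∎

## 5. Proof of Theorem 1(b)

By linearity we may assume $\|u_0\|=\|u_1\|=1$. From now on, Theorem 2 is used with $\Gamma=\partial\Omega$.

### Reduction to a nonresonant domain

Call a domain *nonresonant* if its Dirichlet eigenvalues are simple and rationally independent. We use the following theorem of Privat and Sigalotti [PS], in the form stated in [DJT, Theorem 3.4].

*Let $\mathcal B$ be a closed ball containing $\overline\Omega$ in its interior, and let $n\ge2$. Among the $C^n$ diffeomorphisms of $\mathcal B$ that are the identity on $\partial\mathcal B$, those that map $\Omega$ to a nonresonant domain form a residual set.*

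We need a $C^\infty$ version. For small $\varepsilon'>0$, let $\mathcal Z$ be the set of smooth fields $Z$ supported in $\mathcal B$ with $\|Z\|_{C^k}<\varepsilon'$. It is open in a Fréchet space, so it is a Baire space. For a nonzero finitely supported integer sequence $(q_j)$, consider the condition
$$
\sum_j q_j\lambda_j\big((\mathrm{id}+Z)\Omega\big)\ne0 .
$$
It is open in the $C^1$ topology, by the min–max principle. It is also dense in $\mathcal Z$: take a $C^n$-small correction given by the theorem, with $n$ arbitrarily large, cut it off outside a neighbourhood of $\overline\Omega$, and mollify it. By Baire's theorem, some $Z\in\mathcal Z$ makes $\Omega'=(\mathrm{id}+Z)\Omega$ nonresonant.

Move $\Omega$ to $\Omega'$ by $\mathrm{id}+\beta(t)Z$, where $\beta$ is smooth, increases from $0$ to $1$, and is constant near both ends. By Lemma 4, this motion sends $u_0$ and $\overline{u_1}$ to states $u_0'$ and $\overline{u_1'}$ in $\mathcal D^m(\Omega')$. They lie in $\mathcal D^\infty(\Omega')$ if the data lie in $\mathcal D^\infty$. The reversed motion sends $u_1'$ to $u_1$.

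If a loop $h'$ for $\Omega'$ steers $u_0'$ to $u_1'$, we insert $h'(t)\circ(\mathrm{id}+Z)$ between these two motions. For part (a), we give each of the three pieces duration $T/3$. For part (b), we give the outer pieces duration $1$ and take $\varepsilon'$ small. So **in both parts of Theorem 1 we may assume that $\Omega$ is nonresonant**.

### Approaching the ground state in $\mathcal D^m$

**Proposition 8.** *Let $\Omega$ be nonresonant, let $\varepsilon>0$, and let $u\in\mathcal D^m$ with $\|u\|=1$. Let $\mathcal R$ be the closure in $\mathcal D^m$ of the set of states reachable from $u$ by $C^\infty$ loops, of any duration, with $\|h-\mathrm{id}\|_{C^k}\le\varepsilon$. Then $\phi_1\in\mathcal R$.*

*Proof.* The propagators of these loops are bounded on $\mathcal D^m$, by Lemma 4 and the closed graph theorem. The loops can be concatenated, so their propagators preserve $\mathcal R$. In particular $e^{-itA}$ preserves $\mathcal R$ for $t\ge0$, and by recurrence also for $t<0$.

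Fix $n\ge2$ and put $\omega=\lambda_n-\lambda_1$. Choose a smooth compactly supported real field $Y$ with $Y\cdot\nu=b_1b_n$ on $\partial\Omega$. By (2) we have $b_n\not\equiv0$, so $\kappa=\int_{\partial\Omega}b_1^2b_n^2>0$. For real $\beta\in C_c^\infty(0,1)$, $\alpha\in\mathbb R$ and small $\eta>0$, consider the loop $\mathrm{id}+X$ with
$$
X(t,y)=\eta\,\beta(\eta t)\cos(\omega t+\alpha)\,Y(y),\qquad0\le t\le1/\eta .
$$
We have $\|X\|_{C^j}=O(\eta)$ for each $j$. So $V_\eta=e^{iA/\eta}U(1/\eta,0)$ preserves $\mathcal R$ for small $\eta$. By Lemma 5 with $\Lambda=1$, the operators $V_\eta$ are bounded on each $\mathcal D^\mu$, uniformly in $\eta$.

We compute the limit of $V_\eta$. By (6), in $\mathcal L(\mathcal D^1,L^2)$,
$$
B(t)=\eta\beta(\eta t)\sum_\pm e^{\pm i(\omega t+\alpha)}G^\pm+O(\eta^2),\qquad G^\pm=\tfrac12\big([\Delta,S_Y]\mp\omega S_Y\big).
$$
Put $G^\pm_{lj}=\langle\phi_l,G^\pm\phi_j\rangle$. By (7), $G^\pm_{lj}=\langle G^\mp\phi_l,\phi_j\rangle$, so each row of these matrices belongs to $\ell^2$.

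Fix $v(0)\in\mathcal D^{m+1}$ and put $c^\eta(s)=e^{isA/\eta}v(s/\eta)$ for $0\le s\le1$. By Lemma 5, $c^\eta$ is uniformly bounded in $\mathcal D^1$. By the equation, it is then uniformly Lipschitz in $L^2$. So the family $(c^\eta)$ is relatively compact in $C([0,1];L^2)$. Its coordinates satisfy
$$
i\frac{dc_l^\eta}{ds}=\beta(s)\sum_\pm\sum_je^{\pm i\alpha}e^{i(\lambda_l-\lambda_j\pm\omega)s/\eta}\,G^\pm_{lj}c^\eta_j+O(\eta).
$$
For fixed $l$, the sum over $j$ converges uniformly in $s$ and $\eta$, because the row is in $\ell^2$ and $c^\eta$ is bounded in $\mathcal D^1$.

Integrate in $s$ and let $\eta\to0$ along a convergent subsequence. By the Riemann–Lebesgue lemma, only the terms with $\lambda_l-\lambda_j\pm\omega=0$ survive. By nonresonance, these are $(l,j)=(1,n)$ for the sign $+$ and $(l,j)=(n,1)$ for the sign $-$. By (7), $G^+_{1n}=G^-_{n1}=-\kappa/2$. So the limit solves
$$
ic_1'=-\tfrac\kappa2\beta e^{i\alpha}c_n,\qquad ic_n'=-\tfrac\kappa2\beta e^{-i\alpha}c_1,\qquad c_l'=0\quad(l\ne1,n).
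$$
This system has a unique solution. Hence $V_\eta v(0)\to Vv(0)$ in $L^2$, where $V$ acts on $(c_1,c_n)$ by
$$
\begin{pmatrix}\cos\vartheta&ie^{i\alpha}\sin\vartheta\\ ie^{-i\alpha}\sin\vartheta&\cos\vartheta\end{pmatrix},\qquad\vartheta=\frac\kappa2\int_0^1\beta,
$$
and fixes the other coordinates.

By interpolation with the uniform bound in $\mathcal D^{m+1}$, the convergence holds in $\mathcal D^m$. By density and the uniform bound in $\mathcal D^m$, it holds for every $v(0)\in\mathcal D^m$. Thus $V$ preserves $\mathcal R$.

The parameters $\vartheta$ and $\alpha$ are arbitrary, so $V$ can be chosen to cancel the $n$-th coordinate of a given state. Doing this for $n=2,\dots,N$ shows that $\mathcal R$ contains a unit vector
$$
a_N\phi_1+\sum_{j>N}\langle\phi_j,u\rangle\phi_j .
$$
Letting $N\to\infty$ along a subsequence gives $a\phi_1\in\mathcal R$ with $|a|=1$. Applying a suitable $e^{-itA}$ gives $\phi_1\in\mathcal R$. ∎

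**Proof of Theorem 1(b).** Take $\delta_*$ from Theorem 2 with time $1$ and $M=\lambda_1^m+1$. By Proposition 8, a small smooth loop steers $u_0$ to a state that satisfies the hypotheses of Theorem 2. That theorem, followed by a period of rest, steers this state exactly to $\phi_1$.

In the same way we steer $\overline{u_1}$ to $\phi_1$. Since $\phi_1$ is real, the reverse of this second loop steers $\phi_1$ to $u_1$. The concatenation of the two loops proves (b). If the data lie in $\mathcal D^\infty$, then by Lemma 4 so do the states to which Theorem 2 is applied, and the loop is smooth. ∎

## 6. Arbitrary time

Let $\ell(t)>0$ be smooth, and put
$$
s(t)=\int_0^t\frac{dt'}{\ell(t')^2},\qquad u(t,x)=\ell^{-d/2}\exp\Big(\frac{i\dot\ell\,|x|^2}{4\ell}\Big)\,w\Big(s(t),\frac x\ell\Big). \tag{21}
$$
A direct computation shows that $u$ solves (1) on $\ell(t)\widetilde\Omega(s(t))$ if and only if
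$$
i\partial_sw=-\Delta w+\tfrac14\ell^3\ddot\ell\,|y|^2w\ \text{ in }\widetilde\Omega(s),\qquad w=0\ \text{ on }\partial\widetilde\Omega(s). \tag{22}
$$
Dots denote derivatives in $t$. A motion $\tilde h$ for $w$ corresponds to the motion $\ell(t)\tilde h(s(t),\cdot)$ for $u$, which has the same regularity. On time intervals where $\ell$ is affine, (22) is exactly (1).

### Proof of Theorem 1(a)

Put $t_*=T/3$.

*Step 1: control during a contraction.* Choose a smooth $\ell>0$ on $[0,t_*)$ with $\ell=1$ near $0$ and $\ell(t)=t_*-t$ for $t\ge t_*/3$. Keep $\widetilde\Omega=\Omega$ until $t_1=t_*/2$. On this first interval, the potential in (22) is smooth and vanishes near both ends. By Lemma 4, $w(s(t_1))\in\mathcal D^m$, and this state is in $\mathcal D^\infty$ if $u_0$ is.

After $t_1$ the potential vanishes, and $s(t)\to\infty$ as $t\to t_*$. So we can run, in the variable $s$, a loop from part (b) that steers $w(s(t_1))$ to $\phi_1$. It ends at some time $t_2<t_*$. After that we keep $\widetilde\Omega=\Omega$, and $w$ remains a unimodular multiple of $\phi_1$.

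*Step 2: stopping the contraction.* Fix a smooth $\gamma:[0,\infty)\to[0,1]$ with $\gamma(\sigma)=\sigma$ near $0$ and $\gamma=1$ on $[\frac12,\infty)$. Let $0<a<\min(\frac12,t_*-t_2)$ and $t_3=t_*-a$. For $t\ge t_3$, redefine
$$
\ell(t)=a-a^2\gamma(\sigma),\qquad\sigma=(t-t_3)/a^2 .
$$
The new function $\ell$ is smooth, and it equals $a-a^2$ for $\sigma\ge\frac12$. We have
$$
\frac{ds}{d\sigma}=(1-a\gamma)^{-2},\qquad\ell^3\ddot\ell=-a(1-a\gamma)^3\gamma''(\sigma).
$$
So the interval $0\le\sigma\le1$ has $s$-length at most $4$. On it, the potential and each of its $s$-derivatives are $O(a)$, and the potential vanishes near both ends.

Consider $w$ at $\sigma=1$. By Lemmas 4 and 5, it belongs to $\mathcal D^\infty$, and $\|A^mw\|$ is bounded independently of small $a$. By Duhamel's formula, it is within $O(a)$ in $L^2$ of a unimodular multiple of $\phi_1$. For small $a$, Theorem 2 therefore gives a smooth loop of $s$-duration $1$ that steers it exactly to such a multiple. This loop ends before $t_3+2a^2<t_*$.

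Thus, for every sufficiently small $a$, we can steer $u_0$ in time $T/3$ to a normalized ground state of $(a-a^2)\Omega$, with the domain at rest near both ends of the motion.

*Step 3: matching the two halves.* Apply the same construction to $\overline{u_1}$, with the same small $a$, and run it backwards on $[2T/3,T]$. This steers a normalized ground state of $(a-a^2)\Omega$ to $u_1$. It remains to match the phases of the two ground states during $[T/3,2T/3]$.

This middle interval has $s$-length $L=T/(3(a-a^2)^2)$. Take $\delta_*$ from Theorem 2 with time $1$ and $M=\lambda_1^m$; it does not depend on $a$. For $|\alpha|\le\delta_*$, apply that theorem to $e^{i\alpha}\phi_1$. We obtain a smooth loop of $s$-duration $1$ that multiplies $\phi_1$ by $e^{-i\alpha}e^{-i\lambda_1}$. Relative to rest, it shifts the phase by $-\alpha$.

Choose $a$ so small that $L\ge\pi/\delta_*+1$. Then $\lceil\pi/\delta_*\rceil$ such loops, followed by rest, fit in the middle interval and produce any prescribed phase. ∎

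### Proof of Theorem 3

For these domains we use the unitary flow of [DJ], recalled in [DJT, Theorem 2.3]. Its solutions are $L^2$ limits of solutions whose pull-backs lie in $C(H_0^1)\cap C^1(H^{-1})$. The transformation (21) preserves this class, so the $L^2$ estimates below hold by density. Put
$$
w_0=e^{i|y|^2/(2T)}u_0,\qquad w_1=e^{-i|y|^2/(2T)}u_1 .
$$
Theorem A gives a family $\widetilde\Omega(s)$, $0\le s\le S_0$, that steers $w_0$ to within $\varepsilon/4$ of $w_1$.

We first make this motion stationary near its ends. Reparametrize time on $[0,\sigma]$ and $[S_0-\sigma,S_0]$ only, and extend all states by zero to $\mathbb R^d$. For both the old and the new motion, (8) shows that $\langle f,w(\sigma)\rangle\to\langle f,w_0\rangle$ as $\sigma\to0$, for every $f\in C_c^\infty(\Omega)$. By density this also holds for $f=w_0$. Since the norm is conserved, $w(\sigma)\to w_0$ in $L^2(\mathbb R^d)$. The same argument applies to the backward solutions starting from $w_1$ at time $S_0$. The two motions agree on $[\sigma,S_0-\sigma]$. So for small $\sigma$, the new motion steers $w_0$ to within $\varepsilon/3$ of $w_1$.

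Extend this motion by rest for $s\ge S_0$, and let $\tilde w$ be the corresponding solution of (1) starting from $w_0$. By recurrence, there are $S_n\to\infty$ with $\|\tilde w(S_n)-w_1\|\le\varepsilon/2$.

For $0<a<1$, take
$$
\ell(t)=\big(a^2+(1-a^2)(2t/T-1)^2\big)^{1/2}.
$$
Then
$$
\ell(0)=\ell(T)=1,\qquad\dot\ell(T)=-\dot\ell(0)=\frac{2(1-a^2)}T,\qquad\ell^3\ddot\ell=\frac{4a^2(1-a^2)}{T^2}.
$$
The total time $s(T)$ is continuous in $a$, and $s(T)\sim\pi T/(2a)$ as $a\to0$. For large $n$ we can therefore choose $a=a_n\to0$ with $s(T)=S_n$.

Let $u$ solve (1) on $\ell(t)\widetilde\Omega(s(t))$ with $u(0)=u_0$, and define $w$ by (21). Then $\|w(0)-w_0\|=O(a_n^2)$. The domains $\widetilde\Omega(s)$ lie in a fixed ball, so the potential in (22) is $O(a_n^2)$. It acts for an $s$-time $O(1/a_n)$, so $\|w(S_n)-\tilde w(S_n)\|=O(a_n)$. Transforming back gives
$$
\|u(T)-u_1\|\le\varepsilon/2+O(a_n),
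$$
which is at most $\varepsilon$ for large $n$. ∎
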